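\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{claim}{Claim}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\m}{\mathsf m}

\title{Finite Entropy and Algebraic Structure\\ for Holomorphic Automorphisms of $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An entire function of one variable has finite topological entropy exactly when it is a polynomial. We prove a counterpart in two variables. Let $F$ be a holomorphic automorphism of $\C^2$ with constant Jacobian and finite entropy. Then every saddle with a transverse homoclinic point lies in a periodic domain biholomorphic to $\C^2$, on which the return map is conjugate to a polynomial H\'enon map. Nothing is assumed about the growth of $F$ or the behaviour of its orbits at infinity.

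As an application, every compactly supported ergodic measure of positive entropy comes from a polynomial map, and an unbounded set of homoclinic points forces infinite entropy.
\end{abstract}

\section{Introduction}

This paper concerns holomorphic automorphisms of $\C^2$ with finite entropy. We show that, when the Jacobian is constant, all their horseshoes come from polynomial maps.

On a noncompact space, Bowen's entropy $h_d$ depends on the distance $d$. The work of Handel and Kitchens \cite{HK}, Patr\~ao \cite{P}, and Caldas and Patr\~ao \cite{CP} removes this dependence. For any continuous map $T$ of a locally compact separable metrizable space,
\[
\sup_\mu h_\mu(T)=h(T)=\min_d h_d(T).
\]
In \cite{CP} this principle is used to show that, for several classes of Lie groups, the entropy of an endomorphism is carried by a torus. In particular, linear maps have no entropy. It is natural to ask what carries the entropy of a nonlinear holomorphic map of a vector space.

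In one variable the answer is known. A polynomial of degree $d$ has entropy $\log d$. A transcendental entire function has infinite entropy, by Wendt \cite{W} and by Benini, Forn\ae ss and Peters \cite{BFP}.

In two variables, a polynomial automorphism with positive entropy is conjugate to a \emph{H\'enon map}, that is, to a composition of maps $(x,y)\mapsto(g(x)-ay,x)$ with $\deg g\ge2$. Its entropy is the logarithm of its degree \cite{FM,S}. Arosio, Benini, Forn\ae ss and Peters \cite{ABFP} proved that $(g(x)-ay,x)$ has infinite entropy when $g$ is transcendental. That is the closest earlier result, and it rests on the special form of the map.

For a general automorphism, transcendence is not the right criterion. The shear $(x,y+e^x)$ has zero entropy, and a H\'enon map has many transcendental conjugates. The question is whether finite positive entropy produces an algebraic structure, in coordinates that are not given in advance.

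We prove that it does (Theorem \ref{th:main}). Suppose that $F$ multiplies a holomorphic volume form by a constant. Let $p$ be a saddle of period $k$ with a transverse homoclinic point, and let $h_p(F)$ be the entropy of its homoclinic class. Then either $h_p(F)=\infty$, or $p$ lies in a domain $\Omega\cong\C^2$ on which $F^k$ is a H\'enon map, of some degree $d$, and
\[
h_p(F)=\frac{\log d}{k}.
\]
Three questions are left open. We do not know whether $\Omega$ can be a proper subdomain of $\C^2$. We do not know whether the hypothesis on the volume form can be removed. And we do not treat invariant measures with unbounded support.

The domain $\Omega$ is the smallest invariant pseudoconvex set containing a horseshoe. Finite entropy bounds the area that returns to the horseshoe. Here we use Ahlfors' theory, which Bedford, Lyubich and Smillie \cite{BLS} brought to H\'enon maps. A Monge--Amp\`ere equation turns the area bound into plurisubharmonic functions that grow exponentially along orbits. Functions of least possible growth then give an invariant algebra of transcendence degree two. The passage from this algebra to an affine variety uses Siegel's counting argument and $L^2$ estimates, in the spirit of Demailly's criterion \cite{D1}.

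Section \ref{sec:pre} constructs the horseshoe and $\Omega$, and proves the area bound. Section \ref{sec:main} proves the theorem. Section \ref{sec:app} draws the consequences for entropy.

\section{Preliminaries}\label{sec:pre}

In this section $F$ is any holomorphic automorphism of $\C^2$. We abbreviate plurisubharmonic to psh, and normalize $dd^c$ so that $dd^c\log|x|=[x=0]$. We write $\beta$ for the Euclidean K\"ahler form and $\|\Theta\|_K$ for the mass of $\Theta$ on $K$. The disc of radius $r$ is $\D_r$, and $\D=\D_1$. The sign $\lesssim$ means inequality up to a constant factor. We use the theory of Bedford and Taylor \cite{BT} freely.

\subsection{Entropy}

Let $h(F)$ be the topological entropy of \cite{CP}. Let $h_c(F)$ be the supremum of the entropies of compact invariant sets, as in \cite{ABFP}. The variational principle gives $h_c(F)\le h(F)$.

For a saddle $p$, let $\Hom(p)$ be the closure of the set of its transverse homoclinic points. Let $h_p(F)\le h_c(F)$ be the supremum of the entropies of the compactly supported ergodic hyperbolic measures homoclinically related to the orbit of $p$.

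A compactly supported ergodic measure of positive entropy is hyperbolic, by Ruelle's inequality. By Katok's theorem \cite{K}, in the form of \cite[Section 2]{BCS}, it is homoclinically related to horseshoes with almost the same entropy. Moreover, if it is related to the orbit of $p$, its support lies in $\bigcup_iF^i(\Hom(p))$.

Until the end of the proof of Theorem \ref{th:main}, $p$ is a fixed saddle with a transverse homoclinic point, and $h_p=h_p(F)$ is finite. Note that $h_p>0$ and $h_p(F^N)=Nh_p$.

\subsection{A Horseshoe}

Choose coordinates $z=(x,y)$ on a ball around $p$ with $W^u_{\rm loc}(p)=\{y=0\}$ and $W^s_{\rm loc}(p)=\{x=0\}$. Put $B_r=\D_r^2$ and $B=B_1$. We scale the coordinates so that $B_3$ is very small. The bidisc $B$ is Runge in $\C^2$.

\begin{definition}[Branch]
A \emph{branch of length $n$} is a holomorphic map $(X,Y)\colon B_2\to B_{1/2}$ such that
\[
F^n(X(\xi,\eta),\eta)=(\xi,Y(\xi,\eta)).
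\]
Its \emph{vertical strip} is $\{(X(\xi,\eta),\eta):(\xi,\eta)\in B\}$. The image of this strip under $F^n$ is its \emph{horizontal strip}.
\end{definition}

The function $X$ is injective in $\xi$, and $Y$ is injective in $\eta$. Distinct branches of the same length have strips with disjoint closures. Branches can be concatenated, by the contraction principle.

Suppose we are given $q$ branches of length one with values in $B_\delta$. Each word $w$ defines a branch $(X_w,Y_w)$, with strips $V_w$ and $H_w$. As the words get longer, these shrink to \emph{stable leaves} $\{x=\gamma_a(y)\}$ and \emph{unstable leaves} $\{y=\gamma'_b(x)\}$ in $B$. The leaves meet in a horseshoe $\Lambda\subset B_\delta\cap\Hom(p)$.

Each family of leaves is indexed by a one-sided shift, which we equip with the uniform Bernoulli measure $\m$. Put
\[
\varphi^s=\int\log|x-\gamma_a(y)|\,d\m(a),\qquad
\varphi^u=\int\log|y-\gamma'_b(x)|\,d\m(b),
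\]
and $T^s=dd^c\varphi^s$, $T^u=dd^c\varphi^u$, $\varphi=\varphi^s+\varphi^u$.

\begin{lemma}\label{le:box}
There is $C_0$ with the following property. For arbitrarily small $\delta$, after replacing $F$ by an iterate, there are $q$ branches as above such that:
\begin{enumerate}
\item $q^{4/3}>e^{h_p}$;
\item $\varphi^s$ is continuous, and $\int_E\log|x-\gamma_a(y)|\,d\m\ge\m(E)\log\delta-C_0$ on $B$ for every Borel set $E$ of stable leaves;
\item three stable leaves are at mutual distance at least $\delta/C_0$.
\end{enumerate}
The last two statements also hold for unstable leaves.
\end{lemma}

\begin{proof}
A horseshoe containing $p$, with entropy above $0.9h_p$, provides $q_0\ge\max(3,e^{0.9h_pN_0})$ branches of a common length $N_0$. Call them letters.

Let $\lambda_u,\lambda_s$ be the multipliers of $p$. The saddle provides a branch of every large length $n$, with $X(0,\eta)=Y(\xi,0)=0$. By Koebe's theorem, $|\partial_\xi X|\asymp|\lambda_u|^{-n}$ for $|\xi|\le1$, and $|\partial_\eta Y|\asymp|\lambda_s|^n$ for $|\eta|\le1$.

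Choose $n,n'$ with $|\lambda_u|^{-n}\asymp|\lambda_s|^{n'}\asymp\delta$. Concatenate the saddle branch of length $n$, any $L$ letters, and the saddle branch of length $n'$. This gives $q=q_0^L$ branches with values in $B_\delta$. Item 1 holds when $L$ is large compared with $n+n'$.

The map $F$ is Lipschitz on a compact set containing all the orbits involved. So two leaves that differ within their first $\ell$ letters are at distance at least $\delta C^{-\ell}$, with $C$ independent of $\delta$ and $L$. This gives item 3. It also gives $\m\{a:|x-\gamma_a(y)|<\delta r\}\le C'r^\alpha$ for some $\alpha>0$, which implies item 2.
\end{proof}

We fix a small $\delta$ and this iterate, which we still call $F$. Put
\[
U=B_{2\delta},\qquad U_j=F^j(U),\qquad P=B_{100\delta},\qquad c_0=\tfrac32\log\delta .
\]
The stable leaves lie in $U_{-1}$ and the unstable leaves in $U_1$. We have $\varphi<c_0$ on $\ov P$. By item 2, the set $Q=\{z\in B:\varphi\le c_0+2\}$ is a compact subset of $B_{1/2}$. The measure $\mu_\Lambda=T^s\wedge T^u$ is an invariant probability on $\Lambda$, and it integrates psh functions.

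\subsection{The Pseudoconvex Envelope}

\begin{lemma}\label{le:cross}
Let $D$ be a pseudoconvex open set. Suppose that $D$ contains the parts in $\ov B_{1/2}$ of a set of stable leaves and of a set of unstable leaves, each of measure at least $1/3$. Then $\ov P\subset D$. If this holds for all the leaves, then $Q\subset D$.
\end{lemma}

\begin{proof}
Choose compact subfamilies of measure $1/4$, and let $\tilde\varphi$ be the sum of their potentials. It is pluriharmonic near $Z=\ov B_{1/2}\setminus D$. The complement of a pseudoconvex set in $\C^2$ satisfies the local maximum principle \cite{Sl}. So the minimum of $\tilde\varphi$ on $Z$ is attained on $\partial B_{1/2}$.

There $\tilde\varphi\ge\frac14\log\delta-C$, whereas $\tilde\varphi\le\frac12\log(101\delta)$ on $\ov P$. Hence $Z$ misses $\ov P$. For the last statement, use $\varphi$ itself.
\end{proof}

An invariant open set containing $\Lambda$ contains all the leaves. If it is also pseudoconvex, it contains $Q$. This justifies the next definition.

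\begin{definition}[Envelope]
The \emph{envelope} $\Omega$ is the smallest invariant pseudoconvex open set containing $\Lambda$. It is the interior of the intersection of all such sets.
\end{definition}

The envelope is connected and contains $M=\bigcup_{j\in\Z}U_j$. We record two consequences of its minimality.
\begin{enumerate}
\item[(E1)] A pseudoconvex open set $D\supset M$ contains $\Omega$. Indeed, the interior of $\bigcap_jF^j(D)$ does.
\item[(E2)] For each compact $K\subset\Omega$ there is $J$ such that $\max_Kv\le\max_{|j|\le J}\max_{F^j(\ov B_\delta)}v$ for all psh $v$ on $\Omega$. Indeed, consider the hulls in $\Omega$ of the sets $\bigcup_{|j|\le J}F^j(\ov B_\delta)$. Their interiors increase to an invariant pseudoconvex set.
\end{enumerate}

The next lemma is a variant of Oka's inequality for currents \cite{FS}.

\begin{lemma}\label{le:oka}
Let $v_n$ be smooth functions, defined near any given compact subset of $\Omega$ for large $n$. Let $\omega_n\ge0$ be smooth $(1,1)$-forms with $\omega_n+dd^cv_n\ge0$ and $\|dd^c\omega_n\|\to0$. Suppose that, in $L^1_{\rm loc}(M)$, $\omega_n\to0$ and $(v_n)$ is bounded. Then a subsequence of $(v_n)$ converges in $L^1_{\rm loc}(\Omega)$ to a psh function.
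\end{lemma}

\begin{proof}
Let $\Omega'\subset\Omega$ be the largest open set on which, locally in $L^1$, $\omega_n\to0$ and $(v_n)$ is bounded. By (E1), it suffices to prove that $\Omega'$ is pseudoconvex. Take an embedded bidisc with coordinates $\zeta$ whose Hartogs figure $\mathcal F=\{|\zeta_1|<\eps\}\cup\{|\zeta_2|>1-\eps\}$ lies in $\Omega'$.

Let $K$ be compact in the bidisc. Take a convex increasing function of $-\log|\zeta_1|+\eps'(|\zeta|^2-3)$ that vanishes where this quantity is negative, and cut it off inside $\mathcal F$. For small $\eps'$ we get a test function $\rho$ with $dd^c\rho\ge0$ outside a compact set $K'\subset\mathcal F$, and $dd^c\rho\gtrsim\beta$ on $K\setminus K'$. Since $\int\Theta\wedge dd^c\rho=\int\rho\,dd^c\Theta$, every positive form $\Theta$ satisfies
\[
\|\Theta\|_K\lesssim\|\Theta\|_{K'}+\|dd^c\Theta\|.
\]

Apply this to $\omega_n$ and to $\omega_n+dd^cv_n$. On the bidisc, $\omega_n\to0$ and $dd^cv_n$ has locally bounded mass. The Poisson--Jensen formula on the discs $\{\zeta_1=\mathrm{const}\}$ then bounds $v_n$ in $L^1_{\rm loc}$. So the bidisc lies in $\Omega'$. Finally, a bounded sequence whose Laplacians have locally bounded mass is relatively compact in $L^1_{\rm loc}$.
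\end{proof}

\begin{lemma}\label{le:osc}
Let $v$ and $\omega\ge0$ be smooth near $Q\cup\ov U_k\cup\ov U_{-l}$, where $k,l\ge1$, and suppose $\omega+dd^cv\ge0$. Let $r_j$ be the $L^1(U)$ distance from $v\circ F^j$ to its mean, and let $e_j=\|F^{j*}\omega\|_U+\|dd^c\omega\|$. Then
\[
r_0\lesssim q^{-k}(r_k+e_k)+q^{-l}(r_{-l}+e_{-l})+e_0 .
\]
\end{lemma}

\begin{proof}
Let $\Theta$ be a smooth positive form. Testing it against $dd^c$ of the compactly supported function $\max(\varphi,c_0+|z|^2)-\varphi$ gives
\[
\|\Theta\|_P\lesssim\int_B\Theta\wedge(T^s+T^u)+\|dd^c\Theta\|.
\]
The image under $F^k$ of the part in $B_\delta$ of an unstable leaf contains $q^k$ leaves. Hence
\begin{equation}\label{eq:q}
q^k\int_B\Theta\wedge T^u\le\int_{B_\delta}F^{k*}\Theta\wedge T^u\lesssim\|F^{k*}\Theta\|_{B_{3\delta/2}}+\|dd^c\Theta\|.
\end{equation}
For the second inequality, test against $\max(\varphi,\psi)-\psi$, with $\psi=C(|z|^2-2.1\delta^2)$ and $C$ large. The same holds for $T^s$ and $F^{-l}$.

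Apply these bounds to smooth approximations of $\omega+dd^c\max(v,c)\ge0$. For every $c$, the Laplacian of $\max(v,c)$ has total variation $\lesssim R$ on $U$, where $R$ is the right side in the statement. Integrating in $c$ gives $\int_{U\cap\{c<v<c+t\}}|\nabla v|^2\lesssim tR$.

Let $c$ be a median of $v$ on $U$. Sobolev's inequality in dimension four, applied to truncations of $v$, gives $|\{|v-c|>t\}\cap U|\lesssim(R/t)^2$. Hence $r_0\lesssim R$.
\end{proof}

\subsection{Area Growth}

We need a weighted form of Ahlfors' islands theorem \cite{A}. The proof by graphs follows Duval \cite{Du}.

\begin{lemma}\label{le:ahlfors}
Fix three disjoint closed discs in $\D_{1/4}$. Let $O\subset\C$ be open with simply connected components, and let $\xi\colon O\to\D$ be holomorphic. Let $0\le\chi\le1$ be continuous and in $W^{1,2}(O)$, with $\xi$ proper on its support. If $\xi$ has $N$ inverse branches in total over the three discs, then
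\[
\int_{|\xi|<3/4}\chi^2|d\xi|^2\lesssim N+\int|d\chi|^2 .
\]
\end{lemma}

\begin{proof}
We may assume $\chi$ smooth. Put $L=\int_{|\xi|<3/4}\chi|d\chi||d\xi|$. Let $\Gamma\subset\D_{1/2}$ consist of four arcs from $a$ to $b$, such that each of its three bounded faces contains one of the discs.

Take a generic small translate $\Gamma+v$ and a generic $\tau\in(0,1)$. Let $n$ be the number of points over $a+v$ with $\chi^2>\tau$. Let $k$ be the number of points over $\Gamma+v$ with $\chi^2=\tau$.

Lift the four arcs from the $n$ points, and keep the lifts that stay in $\{\chi^2>\tau\}$. They form a bipartite plane graph with at least $4n-k$ edges and at most $2n+k$ vertices. So it has at least $2n-2k$ bounded faces, and these lie in $O$.

By the maximum principle, a side of an edge that faces the outside of $\Gamma+v$ cannot border a bounded face. So the bounded faces have at most $6n$ sides in total, and at least $n-4k$ of them have only two. On such a face $\xi$ is injective and covers one of the discs. Thus $n\le N+4k$.

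Integrate in $\tau$ and $v$. The mean of $w\mapsto\sum_{\xi(t)=w}\chi(t)^2$ on a small disc around $a$ is $\lesssim N+L$. The gradient of this function has $L^1$ norm $\lesssim L$ on $\D_{3/4}$. The inequalities of Poincar\'e and Cauchy--Schwarz finish the proof.
\end{proof}

Let $H$ be the graph of a holomorphic function $g\colon\D\to\ov\D_{1/2}$, and put $H(r)=H\cap\{|x|<r\}$. Let $N_n(H)$ be the number of graphs over $\ov\D$, with $|y|<\delta$, that are contained in $F^n(H(20\delta))$.

\begin{lemma}\label{le:area}
Let $s>1$ and $K=1+\sup_ns^{-n}N_n(H)$. The area of $F^n(H(10\delta))\cap P$ is $\lesssim Ks^n$, uniformly in $H$ and $n$.
\end{lemma}

\begin{proof}
Let $\gamma(t)=F^n(t,g(t))$ and $O=\{t\in\D_{20\delta}:\gamma(t)\in B\}$. Fix a smooth subharmonic $\kappa\ge0$ that vanishes on $\D_{10\delta}$ and is large near $|t|=20\delta$. Put $\Phi=\varphi\circ\gamma+\kappa$.

For $c_0+1\le c\le c_0+2$, the function $\chi=(c-\Phi)_+$ is uniformly bounded and has compact support in $O$. Define
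\[
I(c)=\int\chi^2dd^c\Phi,\qquad\text{so that}\qquad I'(c)=2\int\chi\,dd^c\Phi=2\int d\chi\wedge d^c\chi .
\]
Comparing $\Phi$ with $\max(\Phi,c_0+|\gamma|^2/4)$ shows that the area in question is $\lesssim I(c_0+1)$.

The mass of $dd^c\kappa$ is bounded. So is the mass of $dd^c(\varphi^u\circ\gamma)$. Indeed, $F^{-n}$ takes an intersection of $F^n(H)$ with an unstable leaf to an intersection of $H$ with the shifted leaf. The shift preserves $\m$, and $\varphi^u$ is bounded.

\begin{claim}
For every $m\ge1$, we have $I\lesssim Ks^{n+m}+q^{-m}I'$.
\end{claim}

For a word $w$ of length $m$, let $O_w=O\cap\gamma^{-1}(V_w)$ and $\gamma_w=F^m\circ\gamma$. Put $\xi=x\circ\gamma_w$ and $\eta=y\circ\gamma$. The components of $O_w$ are simply connected, because $B$ is Runge. The map $\xi$ is proper on the support of $\chi$ in $O_w$. The measure $dd^c(\varphi^s\circ\gamma)$ lives on the sets $O_w$, where it equals $q^{-m}dd^c(\varphi^s\circ\gamma_w)$.

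Consider the measure $e=|d\chi|^2+\chi\,dd^c\Phi+\chi^2|d\eta|^2$. Its mass is $\lesssim I'$, by Caccioppoli's inequality for the bounded function $\eta$. Let $\theta(x)$ be a cutoff supported in $\D_{1/2}$ and equal to $1$ on $\D_{1/4}$. Then $dd^c\varphi^s-dd^c(\theta\varphi^s)$ is smooth and vanishes for $|x|\ge1/2$. Also $|dd^c\chi^2|\lesssim e$ and $|d\gamma_w|\lesssim|d\xi|+|d\eta|$. Integration by parts and Lemma \ref{le:ahlfors} give
\[
\int_{O_w}\chi^2dd^c(\varphi^s\circ\gamma_w)\lesssim\int_{O_w\cap\{|\xi|<1/2\}}\chi^2|d\xi|^2+e(O_w)\lesssim N_w+e(O_w),
\]
where $N_w$ counts the inverse branches of $\xi$ over three discs.

We choose the discs by item 3 of Lemma \ref{le:box}. A stable leaf moves by $O(\delta^2)$ over $|y|\le\delta$. So there are three disjoint discs, each containing in its interior the set $X_{w'}(\ov\D\times\ov\D_\delta)$ for a word $w'$ of a fixed length $m_0$. An inverse branch over such a disc gives a graph over it with $|y|<\delta$. After $m_0$ more steps it gives a graph over $\ov\D$. Hence $\sum_wN_w\le N_{n+m+m_0}(H)$. Summing over $w$ proves the claim.

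Now put $i=I/(CKs^n)$ with $C$ large, so that $i\le s^m+Cq^{-m}i'$. If $i\ge2s$, choose $m$ with $s^m\le i/2<s^{m+1}$. This gives $i'\gtrsim i^{1+\alpha}$, where $\alpha=\log q/\log s$. Since $i$ is increasing and finite on an interval of length one, $i(c_0+1)\lesssim1$.
\end{proof}

Fix $\omega_0=\chi_0\beta$, where $\chi_0\ge0$ is a cutoff supported in $B_{10\delta}$ and equal to $1$ on $B_{9\delta}$.

\begin{proposition}\label{pr:area}
For every $s>e^{h_p}$, we have $\int\omega_0\wedge F^{n*}\omega_0\lesssim s^{|n|}$.
\end{proposition}

\begin{proof}
Let $e^{h_p}<s_0<s$. Let $\mathcal H$ be the closure of the set of graphs over $\D$, with $|y|<\delta$, that lie in $W^u(p)$. This set is compact. The graphs counted by $N_n(H)$ persist when $H$ is perturbed. In particular they belong to $\mathcal H$ when $H$ does.

\begin{claim}
Some $H_0\in\mathcal H$ has $N_n(H_0)\le s_0^n$ for all $n\ge1$.
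\end{claim}

Suppose not. By compactness, we can assign to each $H\in\mathcal H$ a bounded time $n(H)$ and more than $s_0^{n(H)}$ graphs in $F^{n(H)}(H(20\delta))$. By Koebe's theorem, the preimages of their parts over $\D_{1/2}$ are uniformly separated in $H$. Iterating, we obtain a compact invariant set of entropy at least $\log s_0$. It carries an ergodic measure of entropy greater than $h_p$.

Every point of this set has an iterate $z$ lying on some $H\in\mathcal H$ whose backward images shrink exponentially, by the Schwarz lemma. For typical $z$, this $H$ is contained in the unstable manifold of $z$, and it crosses $W^s(p)$. The stable manifold of $z$ crosses $H$, so it crosses the nearby graphs in $W^u(p)$. Thus the measure is homoclinically related to $p$. This contradicts the definition of $h_p$ and proves the claim.

By Lemma \ref{le:area}, the curve $Z_n=F^n(H_0(10\delta))\cap P$ has area $\lesssim s_0^n$. Consider the lines $V_c=\{x=c+\theta y\}$, with $|c|<20\delta$ and $\theta\in\{0,1/4\}$. Define $N_n^-(V_c)$ like $N_n$, using $F^{-1}$ and vertical graphs.

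Every vertical graph so counted meets $H_0$. Hence $N_n^-(V_c)\le\#(V_c\cap Z_n)$. It follows that $\sum_ns^{-n}N_n^-(V_c)$ is integrable in $c$.

Apply Lemma \ref{le:area} to $F^{-1}$ and $V_c$, and integrate in $c$. The sum over $\theta$ of the forms $\int[V_c]\,dc$ dominates a multiple of $\beta$ on $B_{10\delta}$. This gives the bound for $n\ge0$, and the integral is even in $n$.
\end{proof}

\subsection{$L^2$ Estimates}

Let $\varpi$ be a nowhere vanishing holomorphic $2$-form on $\C^2$, and put $dV=\varpi\wedge\ov\varpi$. For a holomorphic map $g=(g_1,g_2)$, define $Jg$ by $dg_1\wedge dg_2=Jg\,\varpi$. We use two known results, for a psh function $\psi$ on a pseudoconvex open set $D\subset\C^2$.
\begin{enumerate}
\item[(H)] H\"ormander's estimate, in the form of \cite{B}. If $\alpha$ is a $\ov\partial$-closed $(0,1)$-form in $L^2_{\rm loc}$ and $i\ov\alpha\wedge\alpha\le G\,i\partial\ov\partial\psi$ with $G\ge0$ locally bounded, then $\alpha=\ov\partial e$ with $\int|e|^2e^{-\psi}dV\le\int Ge^{-\psi}dV$.
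\item[(OT)] The Ohsawa--Takegoshi--Manivel theorem \cite{D2}. If $0$ is a regular value of $g\colon D\to\C^2$, $g(z)=0$ and $\psi(z)>-\infty$, there is $f\in\mathcal O(D)$, equal to $1$ at $z$ and to $0$ on the rest of $g^{-1}(0)$, with
\[
\int|f|^2(1+|g|^2)^{-3}e^{-\psi}dV\le C|Jg(z)|^{-2}e^{-\psi(z)} .
\]
The constant $C$ is absolute.
\end{enumerate}

\section{Algebraic Structure}\label{sec:main}

We call $F$ \emph{conformally symplectic} if $F^*\varpi$ is a constant multiple of $\varpi$ for some $\varpi$ as above. This includes all automorphisms with constant Jacobian and all their conjugates. Our main result is the following. Its proof comes at the end of the section.

\begin{theorem}\label{th:main}
Let $F$ be a conformally symplectic automorphism of $\C^2$. Let $p$ be a saddle of period $k$ with a transverse homoclinic point. Suppose that $h_p(F)<\infty$, as is the case when $h(F)<\infty$.

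Then there are a domain $\Omega\ni p$ with $F^k(\Omega)=\Omega$ and a biholomorphism $\Omega\to\C^2$ that conjugates $F^k$ to a H\'enon map. If this map has degree $d$, then $h_p(F)=(\log d)/k$.
\end{theorem}

We keep the notation of Section \ref{sec:pre}, so that $F$ has been replaced by an iterate. Put $S=q^2$. A function $v$ on $\Omega$ is \emph{dominated} by $h\colon\Z\to\mathbb R$ if $v\le h(j)$ on $\ov U_j$ for every $j$. By Lemma \ref{le:cross}, a psh function dominated by $h$ is at most $\max(h(j-1),h(j+1))$ on $F^j(\ov P)$.

\subsection{Plurisubharmonic Functions}

\begin{proposition}\label{pr:psh}
There are psh functions $G^+$ and $G^-$ on $\Omega$, not constant on $U$, such that $G^\pm$ is dominated by $C\max(1,S^{\pm j})$.
\end{proposition}

\begin{proof}
By symmetry, it is enough to construct $G^+$. Choose $s$ and $\sigma$ with
\[
\max(q,e^{h_p})<s<q^{4/3},\qquad s^3/q^2<\sigma<q^2 .
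\]

Let $n$ be large, and let $K=\bigcup_{-2n\le j<n}\ov U_j$. If the polynomial hull of $K$ contained $\ov U_n$, it would be forward invariant. It would then contain the entire curve $W^u(p)$, which is impossible. So some polynomial $g$ has $|g|<1$ on $K$ and $|g|>1$ at a point of $\ov U_n$. Choose a smooth bounded strictly pseudoconvex domain $D$ with $K\subset D\subset\{|g|<1\}$.

Let $\ell$ be an integer, to be chosen independently of $n$. Put $\omega=F^{n+\ell}_*\omega_0+\eps\beta$, with $\eps>0$ as small as we please. Then $\|dd^c\omega\|=\|dd^c\omega_0\|$. In the notation of Lemma \ref{le:osc}, Proposition \ref{pr:area} gives $e_j\le C_\ell s^{n-j}$ for $-2n\le j\le n$.

Put $t=\sigma^{2n}$. Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[1,\infty)$. Solve
\[
(\omega+dd^cv)^2=\omega^2+t\,\zeta(v+t)\,\chi_0\beta^2,\qquad \omega+dd^cv>0,\qquad v|_{\partial D}=0 .
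\]
By Guan and Li \cite[Theorem 1.1]{GL}, a problem of this type has a solution in $C^\infty(\ov D)$ as soon as it has a smooth subsolution with the same boundary values. The form $\omega$ need not be closed. Here a large multiple of a defining function of $D$ is a subsolution.

With $\omega'=2\omega+dd^cv>\omega$, the equation reads $dd^cv\wedge\omega'=t\,\zeta(v+t)\chi_0\beta^2$. The maximum principle gives $-t\le v\le0$. Integrating $dd^c(v^2)\wedge\omega'$ by parts gives
\begin{equation}\label{eq:energy}
\int_Ddv\wedge d^cv\wedge\omega\le t\int_D|v|\chi_0\beta^2+\int_Dv^2dd^c\omega\lesssim t^2,
\end{equation}
uniformly in $\ell$ and $n$. Let $m_j$ be the mean of $|v\circ F^j|$ on $U$.

\begin{claim}
For each $k\ge2$, we have $m_{n-k}\le C_kq^{-\ell/2}t+C_{k,\ell}$.
\end{claim}

Consider the graphs $\Gamma=\{y=Y_w(x,\eta)\}$, where $w$ has length $\ell$ and $8\delta<|\eta|<9\delta$. Give this family the uniform probability $\nu$. Then $F^{n*}\omega\gtrsim q^\ell\int[\Gamma]\,d\nu$ on $B$.

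For $(x,y)\in\ov B_{1/2}$, the function $\log|y-Y_w(x,\eta)|$ is negative and subharmonic in $\eta$. By the Poisson formula, its mean on the annulus is at least $9/7$ times its value at any point of $\D_\delta$. So every subfamily has potential at least $\frac97\varphi^u\ge\frac97(\log\delta-C_0)$.

The pseudoconvex set $\{|g\circ F^n|<1\}$ contains all stable leaves, but it does not contain $\ov P$. Since $3/2>9/7$, the proof of Lemma \ref{le:cross} shows that at least half of the graphs meet $\{|g\circ F^n|\ge1\}$ inside $\ov B_{1/2}$.

Extend $\tilde v=v\circ F^n$ by zero. By \eqref{eq:energy}, one of these graphs has $\int_\Gamma|d\tilde v|^2\lesssim q^{-\ell}t^2$. By the maximum principle for $g$, the function $\tilde v$ vanishes on a continuum in $\Gamma$ joining $\{|x|\le1/2\}$ to the boundary. Poincar\'e's inequality gives $\int_\Gamma\tilde v^2\lesssim q^{-\ell}t^2$. The part of $\Gamma$ in $F^{-1}(B_\delta)$ has area $\gtrsim1$, so it contains a point where $|\tilde v|\lesssim q^{-\ell/2}t$.

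On the fixed connected open set $U_{-1}\cup\bigcup_{2\le i\le k}F^{-i}(P)$ we have $\tilde v\le0$ and $\Delta\tilde v\ge-C_{k,\ell}$. The mean value inequality along chains of balls proves the claim.

For $0\le j\le n-2$, apply Lemma \ref{le:osc} at the level $j$, between the levels $-2n$ and $n-1$. We get
\[
r_j\lesssim q^{j-n}t+C_\ell\bigl(q^{-2n}(t+s^{3n})+s^n\bigr)=q^{j-n}t+o(\sigma^n/n).
\]
Since $U\cap U_1$ is a nonempty open set, $|m_j-m_{j+1}|\lesssim r_j+r_{j+1}$. Hence
\[
m_0\lesssim q^{-k}t+C_kq^{-\ell/2}t+o(t).
\]
Choose $k$, and then $\ell$, so large that $v\ge1-t$ on half of $B_\delta$ for large $n$. There $(\omega+dd^cv)^2\ge t\beta^2$, so $(\omega+dd^cv)\wedge\beta\ge\sigma^n\beta^2$. It follows that $r_0+e_0\gtrsim\sigma^n$. Therefore $r_0\gtrsim\sigma^n$.

Choose $j\in[0,n-2]$ that maximizes $r_jS^{-j}$. Then $\sigma^nS^j\lesssim r_j\lesssim\sigma^{2n}$, so $n-j\to\infty$. For fixed $i\ge1$ and large $n$, we have $r_{j+i}\le S^ir_j$. Lemma \ref{le:osc}, applied between the levels $-2n$ and $j$, gives $r_{j-i}\lesssim q^{-i}r_j+o(r_j)$.

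Let $v_n=(v\circ F^j+m_j)/r_j$ and $\omega_n=F^{j*}\omega/r_j$. By (E1), the pseudoconvex domains $F^{-j}(D)$ eventually contain any compact subset of $\Omega$. So Lemma \ref{le:oka} applies, and gives a psh limit $G^+$.

This limit has $r_0=1$, $r_i\le S^i$ and $r_{-i}\lesssim q^{-i}$ for $i\ge1$. Hence $G^+\circ F^i$ has norm $\lesssim\max(1,S^i)$ in $L^1(U)$. The mean value inequality and (E2) give the domination.
\end{proof}

\subsection{Functions of Least Growth}

For a psh function $v\ge0$ on $\Omega$, let $\rho^u(v)$ be the infimum of the numbers $c$ such that $v<c$ on the parts in $\ov B_{1/2}$ of a set of unstable leaves of measure at least $1/3$. Define $\rho^s(v)$ in the same way. By Lemma \ref{le:cross},
\begin{equation}\label{eq:rho}
\max_{\ov P}v\le\max(\rho^u(v),\rho^s(v)).
\end{equation}

\begin{lemma}\label{le:weights}
There are numbers $L_n\to\infty$ and functions $h_n\colon\Z\to[L_n,\infty)$ with the following properties.
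\begin{enumerate}
\item $h_n(j\pm1)\le Sh_n(j)$ and $|j|\lesssim h_n(j)$.
\item If $v$ is psh, dominated by $mh_n$, and $\max_{\ov U}v\ge-mL_n$, then $\max_Kv\le\max_{\ov U}v+C_Km$ for each compact $K\subset\Omega$.
\item There are psh functions $v_n^u,v_n^s\ge0$, vanishing on $\ov U$ and dominated by $h_n$, with $\rho^u(v_n^u)>1/2$ and $\rho^s(v_n^s)>1/2$.
\end{enumerate}
The constants do not depend on $n$.
\end{lemma}

\begin{proof}
For real $a,b\ge1$, put $h_{a,b}(j)=\max(1,S^{j-b},S^{-j-a})$. Consider the psh functions $v\ge0$ that vanish on $\ov U$ and are dominated by $h_{a,b}$. Let $R^u(a,b)$ and $R^s(a,b)$ be the suprema of $\rho^u$ and $\rho^s$ over them. By homogeneity, $R^u$ and $R^s$ are continuous.

Let $k=\lfloor a\rfloor$. The map $F^k$ sends a stable leaf injectively into the part in $U$ of another leaf. This part is a disc on which $v\circ F^{-k}\le1$. The image of $\{|y|\le1/2\}$ is exponentially small in $k$. By Koebe's theorem it contains a disc of comparable size on which $v\circ F^{-k}=0$. The two constants theorem gives $R^s(a,b)\lesssim1/a$. Likewise $R^u(a,b)\lesssim1/b$.

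The function $v=(G^+-\max_{\ov U}G^+)_+$ is dominated by $CS^bh_{a,b}$ for every $a$. So $\rho^s(v)=0$. As $v$ is not identically zero on $P$, \eqref{eq:rho} gives $\rho^u(v)>0$. Thus $R^u(a,b)\gtrsim S^{-b}$, and likewise $R^s(a,b)\gtrsim S^{-a}$.

It follows that $R^u-R^s$ changes sign on $[n,\infty)^2$. Choose a zero $(a,b)$ there. Let $1/L_n$ be the common value, and put $h_n=L_nh_{a,b}$. Since $L_n\gtrsim\max(a,b)$, items 1 and 3 hold.

For item 2, replace $v$ by $(v-\max_{\ov U}v)_+$, which is dominated by $2mh_n$. Let $c_i$ and $c_i'$ be the maxima of $v\circ F^i$ on $\ov U$ and on $\ov P$. Applying \eqref{eq:rho} to $(v\circ F^i-c_i)_+$ gives $c_i'-c_i\le2mS^{|i|}$. On a fixed open subset of $U$ we have $v\circ F^{i\pm1}\le c_i$. So the two constants theorem gives $c_{i\pm1}-c_i\lesssim c'_{i\pm1}-c_{i\pm1}$. Hence $c_i\lesssim mS^{|i|}$, and (E2) concludes.
\end{proof}

\begin{lemma}\label{le:crossing}
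There are psh functions $\Psi_n\ge0$ on $\Omega$, dominated by $Ch_n$ and locally uniformly bounded, with $\int_U(dd^c\Psi_n)^2\gtrsim1$.
\end{lemma}

\begin{proof}
By Lemma \ref{le:weights}, $v_n^u$ and $v_n^s$ are locally uniformly bounded. Hence they are bounded in $W^{1,2}_{\rm loc}$. For a word $w$ of length $m\ge2$ we have $H_w\subset U_1$ and $V_w\subset U_{-1}$. Define on $B$
\[
v_1(\xi,\eta)=v_n^u(\xi,Y_w(\xi,\eta)),\qquad v_2(\xi,\eta)=v_n^s(X_w(\xi,\eta),\eta).
\]

For at least two thirds of the words, $v_1\ge1/2$ somewhere on $\ov\D_{1/2}\times\D_\delta$. The symmetric statement holds for $v_2$. Also $\int_B|\partial_\eta v_1|^2=\int_{H_w}|\partial_yv_n^u|^2$, similarly for $v_2$, and the strips are disjoint. So some word has both properties and satisfies
\[
\|\partial_\eta v_1\|_{L^2}+\|\partial_\xi v_2\|_{L^2}\lesssim q^{-m/2}.
\]

Let $\bar v_1(\xi)$ be the mean of $v_1$ in $\eta$. It is subharmonic and nonnegative, it vanishes on $\D_{2\delta}$, and it is at least $1/4$ somewhere on $\ov\D_{1/2}$. By Jensen's formula, $dd^c\bar v_1(\D_{3/4})\gtrsim1$. The same holds for the mean $\bar v_2(\eta)$ of $v_2$ in $\xi$. Poincar\'e's inequality gives $\|v_i-\bar v_i\|_{L^2}\lesssim q^{-m/2}$.

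Fix a cutoff $\chi$ in $B$ equal to $1$ on $B_{3/4}$, and put
\[
\langle v_1,v_2\rangle=\int\chi\,dd^cv_1\wedge dd^cv_2=-\int dv_1\wedge d^cv_2\wedge dd^c\chi .
\]
Expand the last integral in real partial derivatives. The terms containing $\partial_\eta v_1$ or $\partial_\xi v_2$ are $O(q^{-m/2})$. The others have the form $\int\theta\,\partial_\xi v_1\,\partial_\eta v_2$, with $\theta$ a test function. For $d=v_1-\bar v_1$, two integrations by parts give
\[
\int\theta\,\partial_\xi d\,\partial_\eta v_2=\int\theta\,\partial_\eta d\,\partial_\xi v_2+O(\|d\|_{L^2})=O(q^{-m/2}).
\]
Treating $v_2$ in the same way, we get $\langle v_1,v_2\rangle=\langle\bar v_1,\bar v_2\rangle+O(q^{-m/2})$. This is $\gtrsim1$ for a fixed large $m$.

Since $F(V_w)\subset U$, we may take $\Psi_n=v_n^u\circ F^{m-1}+v_n^s\circ F^{-1}$.
\end{proof}

From now on, limits in $n$ are taken along a fixed nonprincipal ultrafilter.

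\begin{definition}[Limit Algebra]
For $m\ge1$, let $A_m$ be the space of limits of sequences $f_n\in\mathcal O(\Omega)$ that are uniformly bounded on $U$, with $\log|f_n|$ dominated by $mh_n+C$ for some $C$. Put $A=\bigcup_mA_m$.
\end{definition}

By Lemma \ref{le:weights}, these sequences converge locally uniformly on $\Omega$, and $A$ is an algebra invariant under $F^{\pm1}$. For $0\ne f\in A_m$, the same lemma gives $\max_{\ov P}|f|\le e^{Cm}\max_{\ov U}|f|$. So $f$ vanishes to order at most $Cm$ at $p$, and
\begin{equation}\label{eq:dim}
\dim A_m\lesssim m^2 .
\end{equation}

The volume form enters as follows. The measure $F^{j*}dV$ is $c^jdV$ for a constant $c$, and $|j|\lesssim h_n(j)$. So the mean value inequality gives:
\begin{enumerate}
\item[(V)] If $f$ is holomorphic, $\int_\Omega|f|^2e^{-\psi}dV\le1$, and $\psi$ is psh and dominated by $mh_n$ with $m\ge1$, then $\log|f|$ is dominated by $Cmh_n$.
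\end{enumerate}
For the same reason, Cauchy's estimates show that $Jg\in A$ when $g\in A^2$.

\begin{proposition}\label{pr:nonconstant}
The algebra $A$ contains a nonconstant function.
\end{proposition}

\begin{proof}
Let $u$ be the largest psh function on $D=\{\Psi_n<L_n\}$ with $u\le L_n$, and $u\le0$ on $\ov U$. Put
\[
\hat u=\max(u,4\Psi_n-2L_n)\ \text{ on }D,\qquad\hat u=4\Psi_n-2L_n\ \text{ on }\Omega\setminus D.
\]
Then $\hat u\ge0$ is psh on $\Omega$ and dominated by $Ch_n$. For large $n$ it equals $u$ on $P$. By Lemma \ref{le:weights} it is locally uniformly bounded. In particular $u\lesssim\operatorname{dist}(\cdot,U)$ on $P$, by the two constants theorem on lines through $p$.

On a hyperconvex domain, the Monge--Amp\`ere mass of the relative extremal function of $\ov U$ is the capacity of $\ov U$. Exhausting $D$ by such domains, we get
\[
\int_{\ov U}(dd^cu)^2\ge\int_{\ov U}(dd^c\Psi_n)^2\gtrsim1 .
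\]

Fix round balls $U\Subset B'\Subset B''\Subset P$ centred at $p$. Let $\tilde u\ge u$ be the psh function that is maximal in $B'$ and equals $u$ outside $\ov{B'}$.

\begin{claim}
We have $\tilde u-u\gtrsim1$ on a set $E\subset B'$ of volume $\gtrsim1$.
\end{claim}

Let $a=\max_{\ov U}\tilde u$. By the definition of $u$, we have $\tilde u-a\le u$. For a cutoff $\chi$ in $B'$ equal to $1$ on $\ov U$,
\[
1\lesssim\int\chi\bigl((dd^cu)^2-(dd^c\tilde u)^2\bigr)=\int(u-\tilde u)\,dd^c\chi\wedge dd^c(u+\tilde u)\lesssim a .
\]
Take a point of $\ov U$ where $\tilde u=a$, and a ball around it of fixed small radius, on which $u\le a/4$. By the mean value inequality, $\tilde u\ge a/2$ on a definite proportion of this ball. This proves the claim.

Let $w=\tilde u+\eps(|z|^2-2)$ on $B''$, with $\eps$ small and fixed, and put $\rho=w-u$. Then $\rho\ge\eps$ on $E$, and $\rho\le-\eps$ outside $\ov{B'}$.

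Let $\kappa$ be smooth and convex, with $\kappa(t)=0$ for $t\le-\eps$, $\kappa(t)=t$ for $t\ge\eps$, and $\kappa''>0$ in between. The function $\psi=\hat u+\kappa(\rho)$ is psh on $\Omega$. It satisfies $\psi\ge w$ on $B''$, with equality on $E$, and $dd^c\psi\ge\kappa''(\rho)\,d\rho\wedge d^c\rho$.

Let $\theta$ be a smooth step from $0$ to $1$ on $[-\eps/2,\eps/2]$. Let $m$ be large, and let $\mathcal B$ be the space of holomorphic functions in $L^2(B'',e^{-mw}dV)$. For $f_0\in\mathcal B$, solve $\ov\partial e=\ov\partial(\theta(\rho)f_0)$ with least norm. By (H), the function $f=\theta(\rho)f_0-e$ is holomorphic on $\Omega$, depends linearly on $f_0$, and
\begin{equation}\label{eq:hor}
\int_\Omega|e|^2e^{-m\psi}dV\lesssim\frac1m\int_{B'}|f_0|^2e^{-mw}dV .
\end{equation}

Let $\mathcal Q_E$ and $\mathcal Q_{B'}$ be the Hermitian forms on $\mathcal B$ obtained by integrating over $E$ and over $B'$. For $z_0\in E$, apply (OT) with $g=\sqrt{\eps m}\,(z-z_0)$ and weight $mw-|g|^2$. It shows that the Bergman density of $\mathcal B$ at $z_0$ is $\gtrsim m^2$. So $\operatorname{tr}\mathcal Q_E\gtrsim m^2$.

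On functions vanishing to order $k$ at $p$, the form $\mathcal Q_{B'}$ has norm at most $e^{Cm-k/C}$. So $\operatorname{tr}\mathcal Q_{B'}\lesssim m^2$.

Hence, for a fixed $c>0$, the form $\mathcal Q_E-c\mathcal Q_{B'}$ has trace $\gtrsim m^2$ and norm at most one. It is therefore positive on a plane. Choose $f_0$ in this plane with $\mathcal Q_{B'}(f_0)=1$ and $f(p)=0$.

For a fixed large $m$, \eqref{eq:hor} gives $\int_E|f|^2e^{-m\psi}dV\gtrsim1$ and $\int_\Omega|f|^2e^{-m\psi}dV\lesssim1$. All constants are independent of $n$. By (V), these functions have a limit in $A$. It vanishes at $p$ and is not identically zero.
\end{proof}

\subsection{The Algebraic Model}

\begin{lemma}\label{le:model}
There are a smooth projective surface $X$, a birational map $f$ of $X$, and a meromorphic map $\pi\colon\Omega\dashrightarrow X$ with $\pi\circ F=f\circ\pi$, which identifies $\C(X)$ with the field of fractions of $A$. Moreover, $\pi$ embeds a set $\Omega_0=\{g\ne0\}$, where $0\neq g\in A$, as an open subset of an affine open set $X_0\subset X$.
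\end{lemma}

\begin{proof}
Take a nonconstant $x_1\in A$, and put $x_2=x_1\circ F$, $\pi_0=(x_1,x_2)$ and $J=J\pi_0$. We claim that $J\not\equiv0$.

Otherwise the foliation $dx_1=0$ is invariant. Since $\Lambda$ is not pluripolar, it contains a periodic point where $dx_1\ne0$. The leaf through this point is its local stable or unstable manifold. Then $x_1$ is constant on the global one, whose closure contains $\Lambda$. This is a contradiction.

If $N$ elements of $A$ are linearly independent over $\C(x_1,x_2)$, then $\dim A_m\gtrsim Nm^2$ for large $m$. By \eqref{eq:dim}, the field of fractions of $A$ is finite over $\C(x_1,x_2)$. This gives $X$, $f$ and $\pi$.

Let $z\ne z'$ have the same image under $\pi_0$, with $J(z)J(z')\ne0$. Let $\pi_{0,n}\to\pi_0$ be as in the definition of $A$. There are $z_n\to z$ and $z_n'\to z'$ that $\pi_{0,n}$ sends to a common regular value. Apply (OT) and (V). In the limit we get a function that separates $z$ from $z'$. It lies in $A_m$, for an $m$ that does not depend on $z$ and $z'$.

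So, for large $m$, a basis of $A_m$ maps $\{J\ne0\}$ injectively into an affine surface birational to $X$. Take for $X_0$ a small principal open subset of this surface.
\end{proof}

After blowing up, we may assume that $\pi_0$ defines a morphism $X\to\mathbb P^2$, and that $f$ is algebraically stable \cite{DF}. Let $H$ be the pullback of the Fubini--Study form. Its class is nef and big.

We use a version of Nevanlinna's characteristic. Let $\nu$ be the average, for $z$ distributed by $\mu_\Lambda$, of normalized Lebesgue measure on the ball of radius $6\delta$ around $z$. Each of these balls contains $\ov U$. For a closed positive $(1,1)$-current $R$ on $\Omega$, write $F^{k*}R=dd^c\psi$ on $P$ and put
\[
\mathcal N_k(R)=\int\psi\,d\nu-\int\psi\,d\mu_\Lambda\gtrsim\|F^{k*}R\|_U .
\]

For a smooth closed $(1,1)$-form $\theta$ on a blow-up of $X$, put $\tau_k(\theta)=\mathcal N_k(\pi^*\theta)$, extending by linearity. If $T=\theta+dd^c\gamma\ge0$ with $\gamma\le0$, the invariance of $\mu_\Lambda$ gives
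\begin{equation}\label{eq:fmt}
\tau_k(\theta)=\mathcal N_k(\pi^*T)+\int|\gamma\circ\pi\circ F^k|\,d\nu+O(1).
\end{equation}
So $\tau_k$ depends only on the class, up to $O(1)$, and is bounded below on each big class.

Let $t_k=\tau_k(H)$. Then
\[
t_k=\tfrac12\int\log(1+|\pi_0\circ F^k|^2)\,d\nu+O(1),\qquad\tau_k(f^{n*}H)=t_{k+n}+O(1).
\]
By \eqref{eq:q} and its stable analogue, $t_k\gtrsim q^{|k|}$. By compactness of normalized potentials, $\mathcal N_0\circ\pi^*$ is bounded on closed positive currents of bounded mass on $X$. So $t_k\lesssim\deg f^k$. Hence the dynamical degree $\lambda$ of $f$ exceeds one, and $t_k\lesssim\lambda^{|k|}$ by \cite{DF}.

Since $H$ is big, every $0\ne g\in A$ satisfies
\begin{equation}\label{eq:growth}
\int\bigl|\log|g\circ F^k|\bigr|\,d\nu+\mathcal N_k([g=0])\lesssim t_k,\qquad\max_{\ov U_k}\log|g|\lesssim\lambda^{|k|}.
\end{equation}

Let $\omega_X$ be a K\"ahler form on $X$. By \cite{DF} and \cite[Section 2]{DDG}, $\lambda^{-k}(f^{\pm k})^*\omega_X$ converges to a nonzero closed positive current $T^\pm$. These currents give no mass to curves, and $(f^{\pm1})^*T^\pm=\lambda T^\pm$.

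\begin{lemma}\label{le:smt}
A nonzero closed positive current $T$ on $X$, with $T\le T^+$ or $T\le T^-$, has positive mass on $\pi(\Omega_0)$.
\end{lemma}

\begin{proof}
Assume that $T\le T^+$ has no mass there. The other case is symmetric. Fix large numbers $n$ and $b$.

Take a blow-up $Y$ of $X$ on which $f^n$ becomes a morphism to $X$. Let $T_Y=\theta+dd^c\gamma$, with $\gamma\le0$, be the lift of $T$ that gives no mass to curves. Its class is nef. Blowing up a point with Lelong number $r$ lowers $\theta^2\ge0$ by $r^2$. So we may assume that all Lelong numbers of $T_Y$ are less than $1/b$.

By Skoda's theorem, $e^{-2b\gamma}$ is integrable on $Y$. Pulling back $e^{-2b\gamma}H^2$, we get
\begin{equation}\label{eq:skoda}
\int_\Omega e^{-2b\gamma\circ\pi}|J|^2(1+|\pi_0|^2)^{-3}dV<\infty .
\end{equation}

The current $\pi^*T_Y$ vanishes on $\Omega_0$, so it is a divisor. Its components are contracted by $\pi$, so $J$ vanishes on them. By \eqref{eq:skoda}, a component along which $J$ has order $e\ge1$ has coefficient less than $(1+e)/b$. Hence $\pi^*T_Y\le\frac2b[J=0]$.

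Next, compose the integrand of \eqref{eq:skoda} with $F^k$, for $k\ge1$. Its integral against $\nu$ is $\lesssim C^k$. Jensen's inequality and \eqref{eq:growth} give $b\int|\gamma\circ\pi\circ F^k|\,d\nu\le Ct_k+O(k)$. So \eqref{eq:fmt} yields
\[
\tau_k(\theta)\le\frac Cb\,t_k+O(k),
\]
with $C$ independent of $Y$ and $b$.

The number $\theta\cdot H=\int T\wedge H$ is positive, and we rescale so that it equals one. Since $T$ is dominated by a multiple of $T^+$, we have $\theta\cdot f^{n*}H\le C_1\lambda^{-n}$. Put $\eps=2C_1\lambda^{-n}$ and $a=3H\cdot f^{n*}H$.

The nef class $\theta'=a\theta+\eps H$ satisfies $\theta'^2\ge2a\eps>2\theta'\cdot f^{n*}H$. So $\theta'-f^{n*}H$ is big, by Siu's inequality. Therefore
\[
t_{k+n}\le(Ca/b+\eps)\,t_k+O(k).
\]
Choose $n$, and then $b$, so that the factor is less than $1/2$. Then $t_k=O(k)$, which contradicts $t_k\gtrsim q^k$.
\end{proof}

\begin{lemma}\label{le:sharp}
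For all $n$ in a set of the ultrafilter and all $j$, we have $\lambda^{|j|}\lesssim h_n(j)$. Consequently, if $g\in\mathcal O(\Omega)$ and $\log|g|$ is dominated by $m\lambda^{|j|}+C'$, then $g\in A_{Cm}$.
\end{lemma}

\begin{proof}
By Lemma \ref{le:smt}, there is a cutoff $0\le\chi\le1$ supported in $\pi(\Omega_0)$ with $\int\chi^2\omega_X\wedge T^->0$. The masses of the currents $R_k=\lambda^{-k}f^{k*}(\chi^2\omega_X)$ tend to this number. By the Cauchy--Schwarz inequality, $dR_k=O(\lambda^{-k/2})$. So every limit of $(R_k)$ is closed, nonzero and at most $T^+$.

By Lemma \ref{le:smt} again, some compact subset of $\pi(\Omega_0)$ has $R_k$-mass $\gtrsim1$ for all large $k$. Thus there is a smooth form $\alpha\ge0$, with compact support in $\Omega_0$, such that $\int\alpha\wedge F^{j*}\alpha\gtrsim\lambda^{|j|}$ for large $|j|$.

The map $\pi_0$ is an immersion on $\Omega_0$. So $\alpha\lesssim dd^c\psi_n$, where $\psi_n=\log(1+|\pi_{0,n}|^2)$. By (E2),
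\[
\int\alpha\wedge F^{j*}\alpha\lesssim\int\psi_n\circ F^j\,dd^c\alpha\lesssim h_n(j).
\]
For the last statement, use the constant sequence $g$.
\end{proof}

\begin{lemma}\label{le:onto}
After shrinking $X_0$, the map $\pi\colon\Omega_0\to X_0$ is a biholomorphism.
\end{lemma}

\begin{proof}
The map $\pi_0$ makes $\{J\ne0\}$ a Stein Riemann domain over $\C^2$. Let $r$ be its boundary distance. By Oka's theorem, $-\log r$ is psh. By \eqref{eq:growth} and the quantitative inverse function theorem, $r\ge|J|^2\exp(-C\lambda^{|j|})$ on $\ov U_j$. For the same reason, $r\gtrsim|J|^2$ on each compact set. So $\psi=\log^+(|J|^2/r)$ extends to a psh function on $\Omega$, dominated by $C\lambda^{|j|}$.

Consider the holomorphic functions $g$ on $\Omega$ with
\[
\int|g|^2e^{-2\psi}(1+|\pi_0|^2)^{-3}dV<\infty .
\]
By (V) and Lemma \ref{le:sharp}, they all lie in one space $A_m$. So they have a finite orthonormal basis $g_1,\dots,g_N$, made of rational functions on $X$. By (OT) and continuity,
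\[
\sum_i|g_i|^2\gtrsim|J|^2e^{2\psi}(1+|\pi_0|^2)^{-3}\ge|J|^6r^{-2}(1+|\pi_0|^2)^{-3}.
\]

Shrink $X_0$ so that the $g_i$ are regular on it and $\pi_0$ is \'etale on it. Then $r$ is bounded below on the preimage of each compact subset of $X_0$. So the open set $\pi(\Omega_0)$ is also closed in $X_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $F_0$ be the $k$-th iterate of the given map. The map $F$ of this section is an iterate of $F_0$.

\begin{claim}
The envelope $\Omega$ is an affine surface with function field $\C(X)$.
\end{claim}

Let $\Gamma_i$ be the irreducible components of the curve $\Omega\setminus\Omega_0$. If $\pi$ contracts $\Gamma_i$ to a point, blowing up this point lowers the order of the Jacobian of $\pi$ along $\Gamma_i$. So, after finitely many blow-ups, $\Gamma_i$ is sent nontrivially into a boundary curve $E_i$. Since $\pi$ is injective on $\Omega_0$, it is a local biholomorphism at a general point of $\Gamma_i$.

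Thus the inverse $\sigma\colon X_0\to\Omega$ extends across one point of $E_i$. As $\Omega$ is Stein, Hartogs' theorem extends $\sigma$ across the part of $E_i$ that is smooth in the boundary. In particular, distinct $\Gamma_i$ give distinct $E_i$. The extension is locally biholomorphic, because its Jacobian vanishes on no curve. Hence it is an open embedding.

Take $N$ of the components, and a blow-up $Y$ containing the corresponding curves. Let $Y^\circ\subset Y$ be the union of $X_0$ with these parts of the $E_i$. In the exact sequence $H_2(Y^\circ)\to\Z^N\to H_1(X_0)$, the first map is intersection with the $E_i$. So the image of $H_2(Y^\circ)$ in $H_2(Y)$ has rank at least $N-b_1(X_0)$.

This image is isotropic, because $Y^\circ$ embeds in $\C^2$. Hence $N\le b_1(X_0)+b^+(X)$, where $b^+$ is the positive index of the intersection form. There are therefore finitely many $\Gamma_i$.

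Now let $Y$ contain all the $E_i$, and let $Z$ be the union of the other boundary curves. Then $\sigma$ extends to an open embedding $Y\setminus Z\to\Omega$. It misses only finitely many points, since the normalization of $\Gamma_i$ injects into that of $E_i$. Each missing point determines an end of $Y\setminus Z$, that is, a connected component of $Z$.

Replacing these components by the points, we obtain a smooth compact surface bimeromorphic to $Y$, which is therefore projective. In it, $\Omega$ is the complement of a curve. This curve is connected, because a Stein surface has one end. It supports the polar divisor of $\pi_0$, which is big. And $\Omega$ contains no compact curve. By Nakai's criterion, the curve supports an ample divisor. This proves the claim.

\begin{claim}
The affine surface $\Omega$ is isomorphic to $\C^2$.
\end{claim}

The map $F$ is a regular automorphism of $\Omega$ with dynamical degree $\lambda>1$. By work of Abboud building on Gizatullin, see \cite{Ab1} and \cite[Section 3]{Ab2}, $\Omega$ is rational and one of the following holds.
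\begin{enumerate}
\item[(a)] There is a valuation $v$ with $F_*v=\lambda v$ that is monomial at a crossing of two boundary curves of a completion, with rationally independent weights $s_1,s_2$. This case includes the algebraic torus.
\item[(b)] The surface has no nonconstant unit, and has a completion whose boundary is a chain of rational curves.
\end{enumerate}

The form $\varpi=dx_1\wedge dx_2/J$ is rational. In case (a), let $o_1,o_2$ be its orders along the two curves. The log discrepancy $s_1(1+o_1)+s_2(1+o_2)$ of $v$ with respect to $\varpi$ is homogeneous in $v$. It is preserved by $F$, so it vanishes. Hence $o_1=o_2=-1$. Then $\varpi$ has nonzero integral over a small torus around the crossing. This is impossible, since $\varpi$ is exact on $\C^2$.

So (b) holds. The boundary curves are linearly independent in the Picard group and support an ample divisor, so their intersection matrix is nondegenerate. The link at infinity is therefore a lens space. It embeds in $\C^2$, so it is a sphere by Hantzsche's theorem \cite{Ha}.

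It follows that the Stein surface $\Omega$ is simply connected, and that its intersection form is unimodular. This form is zero, because $\Omega\subset\C^2$. So $\Omega$ is contractible and simply connected at infinity. By Ramanujam's theorem \cite{R}, it is isomorphic to $\C^2$. This proves the claim.

By \cite{FM}, $F|_\Omega$ is conjugate to a H\'enon map. So the homoclinic points of $p$ lie in a compact subset of $\Omega$. Thus $\Lambda\subset\Hom(p)\subset\Omega$, and $\Hom(p)$ is invariant under $F_0$. The sets $F_0^{\pm1}(\Omega)$ are therefore pseudoconvex, invariant under $F$, and contain $\Lambda$. By minimality, $F_0(\Omega)=\Omega$.

For $g\in A$, \eqref{eq:growth} and (E2) show that $\log|g\circ F_0^{\pm1}|$ is dominated by $C\lambda^{|j|}$. So $g\circ F_0^{\pm1}\in A$, by Lemma \ref{le:sharp}. Hence $F_0|_\Omega$ is a polynomial automorphism with positive entropy. It is conjugate to a H\'enon map, of some degree $d$.

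Finally, the measures of positive entropy related to the orbit of $p$ live on the iterates of $\Hom(p)$. By \cite{S}, their entropy for the original map is at most $(\log d)/k$. The measure of maximal entropy of a H\'enon map is related to every saddle \cite{BLS}. This gives equality.
\end{proof}

\section{Application: Entropy of Automorphisms}\label{sec:app}

Let $F$ be a conformally symplectic automorphism of $\C^2$. A \emph{H\'enon domain} of type $(d,k)$ is a domain $\Omega\cong\C^2$ with $F^k(\Omega)=\Omega$, on which $F^k$ is conjugate to a H\'enon map of degree $d$. These domains play the part that the torus plays for the Lie group endomorphisms of \cite{CP}.

\begin{proposition}\label{pr:carried}
Suppose that $h_c(F)<\infty$. Every compactly supported ergodic measure of positive entropy is carried by the iterates of a H\'enon domain. Moreover,
\[
h_c(F)=\sup\frac{\log d}{k},
\]
where the supremum is over the types of the H\'enon domains of $F$, and is zero if there are none.
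\end{proposition}

\begin{proof}
By Katok's theorem, the measure is carried by the iterates of $\Hom(p)$ for some saddle $p$. By Theorem \ref{th:main}, $\Hom(p)$ lies in a H\'enon domain. So the entropy of the measure is at most $(\log d)/k$.

Conversely, a H\'enon domain of type $(d,k)$ contains a compact set on which $F^k$ has entropy $\log d$. The variational principle gives the formula.
\end{proof}

\begin{proposition}
Suppose that $0<h_c(F)<\infty$. Then $F$ is holomorphically conjugate to a H\'enon map, or it has a H\'enon domain different from $\C^2$. In particular, the first case holds when no iterate of $F$ preserves a proper Fatou--Bieberbach domain.
\end{proposition}

\begin{proof}
By Proposition \ref{pr:carried}, there is a H\'enon domain. If it is $\C^2$, we may assume that $F^k$ is a H\'enon map. Then $F$ is a holomorphic automorphism commuting with it. The map $F$ preserves the compact set of points with bounded orbit. It also preserves the class of entire functions $g$ such that $\log|g\circ F^{kj}|\lesssim d^{|j|}$ on each compact set. By \eqref{eq:growth} and Lemma \ref{le:sharp}, these are the polynomials. So $F$ is polynomial, and \cite{FM} applies.
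\end{proof}

\begin{proposition}
Let $p$ be a saddle with a transverse homoclinic point. If $W^s(p)\cap W^u(p)$ is unbounded, then $h(F)=\infty$. In fact, $p$ is homoclinically related to horseshoes of arbitrarily large entropy.
\end{proposition}

\begin{proof}
If $h_p(F)$ were finite, both manifolds would lie in a H\'enon domain. Their intersection would then lie in the compact set of points whose orbits are bounded in that domain. So $h_p(F)=\infty$, and Katok's theorem provides the horseshoes.
\end{proof}

\end{document}
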